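# Commensurability and automorphisms of spherical Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete the classification of spherical Artin groups up to commensurability, and determine the automorphism groups in types E₆, E₇, E₈ and F₄. Both results follow from a rigidity theorem: isomorphisms between finite-index subgroups of the central quotients are induced by holomorphic or antiholomorphic maps.

## 1. Introduction

Let W be an irreducible finite Coxeter group, A its Artin group, and Ā = A/Z(A). Let X be the projectivised complement of the complexified reflection arrangement. Then Ā acts holomorphically on the universal cover X̃.

### Previous results

*Commensurability.* Cumplido and Paris [CuP] reduced the classification to irreducible groups of equal rank. They showed that Aₙ and Bₙ are commensurable, that all irreducible rank-two types are commensurable, and that no other type is commensurable with Aₙ. Soroko [So] separated D₄ from F₄ and H₄. Four pairs remained open:

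(D₆, E₆), (D₇, E₇), (D₈, E₈), (F₄, H₄).

*Automorphisms.* Aut(A) is known in types Aₙ [DG], Bₙ [CC], I₂(m) [GHMR], D₄ [So], Dₙ for n ≥ 6 [CaP], and, since 2026, D₅ [PS]. No type E, F or H appears in the list of solved cases in [PS].

### New results

**Theorem A.** Let W and W′ be irreducible of rank at least 4, not both of type H₄. Let θ: G → G′ be an isomorphism between finite-index subgroups of Ā and Ā′. Then there is a θ-equivariant holomorphic or antiholomorphic diffeomorphism X̃ → X̃′.

**Theorem B.** None of the four pairs above is commensurable. Hence two spherical Artin groups are commensurable if and only if they have the same irreducible components, with multiplicity, after every Bₙ is replaced by Aₙ and every I₂(m) by A₂.

**Theorem C.** Let χ be the automorphism inverting each standard generator.

1. In types E₆, E₇ and E₈, Aut(A) = Inn(A) ⋊ ⟨χ⟩.
2. In type F₄, Out(A) ≅ D_∞ × ℤ/2. It is generated by χ, the graph automorphism, and (σ₁, σ₂, σ₃, σ₄) ↦ (σ₁Δ, σ₂Δ, σ₃Δ⁻¹, σ₄Δ⁻¹).

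We do not determine Aut(A) in types H₃ and H₄.

### Method

Our argument resembles the scheme by which Cassella, Paolini and Paolini [CPP, §§5–6] distinguish first-order theories of Artin groups. They pass to Ā, produce maps in both directions, and apply a rigidity theorem for endomorphisms to the composite. A homological invariant then gives a contradiction.

Here the map in the other direction comes from Hodge theory (§3). We prove the required rigidity theorem, for homomorphisms defined on finite-index subgroups, in §§4–5. The final invariant is a set of intersection numbers (§7).

## 2. Preliminaries

From now on W is irreducible of rank at least 4, with simple reflections S. Roots are real linear forms on the complexified reflection representation V. We identify the set 𝒜 of reflecting hyperplanes with the set of roots up to sign.

Let P = ker(A → W) be the pure Artin group, A⁺ the positive monoid and Δ the Garside element. The variety X is aspherical [De1], and Γ = π₁X = P/⟨Δ²⟩ has finite index in Ā. Linking numbers give the abelianisation lk: P → ℤ^𝒜, and H₁(X) = ℤ^𝒜/ℤ(1,…,1).

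A *parabolic subgroup* is a conjugate Q of some A_I, I ⊂ S. We write z_I = Δ_I², and z_Q for the corresponding conjugate. The vector lk(z_Q) is the indicator function of the hyperplanes of Q. A *half-twist* is a conjugate of a standard generator.

We use the following facts.

**(F1)** The order defined by x ≤ y ⇔ x⁻¹y ∈ A⁺ makes A a lattice with finite intervals [De1]. Put inf x = max{k : Δᵏ ≤ x}.

**(F2)** Every x lies in a smallest parabolic subgroup, which is the same for all nonzero powers of x. For x ∈ A⁺ it is generated by the letters of x. If Q and Q′ are irreducible and z_Q commutes with z_{Q′}, then Q and Q′ are nested or commute elementwise [CGGW, Theorem 2.2 and §§7–8]. In particular, a half-twist is determined by any positive power of it.

**(F3)** Forgetting hyperplanes gives a retraction P → P_I = P ∩ A_I. Parabolic subgroups with the same image in W are conjugate under P. (If w ∈ W conjugates W_I to W_J, the positive lift of the minimal element of wW_I conjugates A_I to A_J.)

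**(F4)** Ā is a domain: for x, y ≠ 1, some conjugate of y fails to commute with x [CPP, Corollary 1.5]. So finite-index subgroups of Ā have trivial centraliser.

### Pencils

A *pencil* is a map f: X → B_f of one of two kinds.

- A *linear pencil* is the projection from a codimension-two flat lying in exactly three or four hyperplanes. Here B_f is ℙ¹ minus three or four points.
- A *quadratic pencil* is f = γ₁γ₃/((γ₁+γ₂)(γ₂+γ₃)), where γ₁, γ₂, γ₃ are simple roots of an A₃ subsystem. Here B_f = ℙ¹∖{0,1,∞}.

All fibres are nonempty, reduced and irreducible. So f_*: Γ → π₁B_f is onto, with finitely generated kernel [Ca, Lemma 5.3].

A *unit* on a variety Y is a nowhere vanishing regular function. Its class in H¹(Y;ℤ) determines it up to a constant factor. We write ≐ for equality up to such a factor.

**Lemma 2.1.**

(a) Any two hyperplanes are joined by a chain in which consecutive ones belong to a common linear pencil. Hence the linear pencils span H¹(X) and embed X as a closed subvariety of ∏B_f.

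(b) Let F, F′: Y → B_f be nonconstant morphisms from a smooth connected variety. If their pullbacks on H¹ differ by a sign ε, then ε = 1 and F = F′.

*Proof.* (a) Outside type H₄, the first claim is irreducibility. In type H₄, consider the chain class containing the three walls of the standard A₃. Each simple reflection preserves one of these walls, hence the class. Since W is transitive on 𝒜, the class is all of 𝒜. The rest follows because ratios of roots generate both H¹(X) and the coordinate ring.

(b) Choose a coordinate with 0, 1, ∞ ∉ B_f. Then F = cF′^ε and 1−F = c′(1−F′)^ε. This forces ε = c = c′ = 1. ∎

## 3. Constructing a holomorphic map

Let Y be a smooth, connected, aspherical quasi-projective variety. Let θ: π₁Y → Γ be injective with image of finite index.

**Lemma 3.1.** After Y is replaced by a finite cover, the following holds. For every pencil f there are a morphism F_f: Y → B_f and a sign ε_f such that f_*θ is induced by F_f if ε_f = 1, and by its complex conjugate if ε_f = −1.

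*Proof.* If B_f has three punctures, f factors through X → X(A₃) = M_{0,5} for some A₃ subsystem. It is then one of the five forgetful maps to M_{0,4}. Otherwise f = x₁/x₂ in a B₃ subsystem. Then (x₁² : x₂² : x₃²) maps X to M_{0,5}, the function f² is a forgetful map, and B_f → M_{0,4} is a double covering.

In both cases X → M_{0,5} is dominant, so the image of Γ has finite index. Write the forgetful map as (λ,x) ↦ λ. Pass to a finite cover of Y whose fundamental group maps into that of the double cover y² = x(x−1)(x−λ).

Let K = ker(f_*θ), a finitely generated group. It maps onto a finite-index subgroup of the fundamental group of a fibre of this family of punctured elliptic curves. So the π₁Y-module H¹(K;ℝ) contains a two-dimensional submodule 𝕃 given by the Legendre monodromy. Projectively, 𝕃 is f_*θ followed by the uniformising representation of π₁B_f.

We now use a theorem of Catanese [Ca, Theorem 5.4 and Lemma 3.2], building on work of Arapura and Bauer. A surjection from π₁Y onto a nonabelian free group, with finitely generated kernel, is induced by a fibration g: Y → C over a curve. Moreover the kernel is the image of the fundamental group of a general fibre.

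Apply this to f_*θ. Over a Zariski open set C° ⊂ C, it shows that 𝕃 is a sub-local system of R¹g_*ℝ. After shrinking C°, the latter is an extension of a system with finite monodromy by a polarisable variation of Hodge structure of weight one.

The system 𝕃 is absolutely irreducible and not unitary, so it lies in the weight-one part. Every irreducible constituent of a polarisable variation underlies a polarisable complex variation [De2, Proposition 1.13]. For 𝕃 the polarisation has signature (1,1). The Hodge line therefore defines an equivariant holomorphic map from the universal cover of C° to the upper or lower half-plane.

This descends to a holomorphic or antiholomorphic map C° → B_f. Near a point of C∖C° it lifts to a half-plane, so it extends over that point. Its composite with g induces f_*θ. Finally, holomorphic maps Y → B_f are algebraic by the big Picard theorem. ∎

**Proposition 3.2.** Suppose W is simply laced or of type F₄, and take Y as in Lemma 3.1. After possibly composing θ with the automorphism induced by complex conjugation, there is a morphism Ψ: Y → X such that:

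- Ψ_* and θ induce the same map to H₁(X);
- f_*Ψ_* is conjugate to f_*θ for every pencil f.

*Proof.* For every unit u on B_f, Lemma 3.1 gives

θ*[u∘f] = ε_f [u∘F_f].  (1)

*Step 1: one A₃ subsystem.* Its four linear pencils can be written as f₁ = x, f₂ = y, f₃ = x/y and f₄ = (1−x)/(1−y). They satisfy (1−f₃)f₂ ≐ (1−f₄)(1−f₂). By (1),

- F₃^{ε₃} ≐ F₁^{ε₁} F₂^{−ε₂},
- F₄^{ε₄} ≐ (1−F₁)^{ε₁} (1−F₂)^{−ε₂},
- (1−F₃)^{ε₃} F₂^{ε₂} ≐ (1−F₄)^{ε₄} (1−F₂)^{ε₂}.

The class of dlog x ∧ dlog y is nonzero on X by Brieskorn's theorem, and θ is injective on rational cohomology. So F₁ and F₂ are algebraically independent, and the three relations are identities in two variables.

The third relation says that F₃ = 1 and F₄ = 1 define the same curve in (ℙ¹∖{0,1,∞})². If ε₁ ≠ ε₂, these curves are F₁F₂ = c and (1−F₁)(1−F₂) = c′, which are distinct. So ε₁ = ε₂, and by symmetry all four signs agree.

The curves are therefore F₁ = cF₂ and 1−F₁ = c′(1−F₂). They coincide only if c = c′ = 1. Thus F₁,…,F₄ are the four pencils of a single map Y → X(A₃).

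*Step 2: simply laced types.* Let Π be a simple system. Its diagram is a tree. So there is a unique Ψ_Π: Y → ℙ(V) on which no root of Π vanishes and which satisfies fΨ_Π = F_f for the pencil f of every edge. These pencils all have the same sign, by Step 1.

Let α ∈ Π. Each edge pencil of s_αΠ is an edge pencil of Π, or belongs to the A₃ spanned by two adjacent edges of Π. By Step 1, Ψ_Π = Ψ_{s_αΠ} and the signs agree.

So the map Ψ = Ψ_Π and the sign do not depend on Π. Using complex conjugation, assume that the sign is +1. Every linear pencil is an edge pencil for some Π. By Lemma 2.1(a), Ψ maps into X and agrees with θ on H¹(X).

*Step 3: type F₄.* Apply Step 2 to the long roots x_i ± x_j. This gives Ψ: Y → X(D₄), which is dominant by the cup product argument of Step 1.

Fix a long root ℓ and put ξ_i = (x_i/ℓ)∘Ψ. By (1) and Lemma 2.1(a), θ*[x₁/ℓ] is the class of a unit u. Let ε be the sign of the pencil of x₁, x₂, x₁±x₂. The linear relation among these forms gives

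u^ε = a(ξ₁+ξ₂)^ε + b(ξ₁−ξ₂)^ε

for constants a and b. So u/ξ₁ is a rational function of ξ₂/ξ₁. Likewise it is a rational function of ξ₃/ξ₁, so it is constant. The same argument applies to every short root. Hence Ψ maps into X and agrees with θ on H¹(X).

In all cases, Lemma 2.1(b) now gives ε_f = 1 and fΨ = F_f for every pencil. ∎

## 4. Recognising half-twists

In §§4–5, W is simply laced or of type F₄.

### The Lawrence–Krammer representation

First let W be simply laced, with (α,α) = 2 for all roots. Put R = ℤ[r^{±1}, t^{±1}]. Cohen and Wales construct a representation ρ of A on the free R-module with basis x_α, α ∈ 𝒜. It has these properties [CW, Theorem 1.2, §3 and §5].

**(L1)** At r = t = 1 it is the permutation representation of W. The matrices of the generators are polynomial in t, and ρ is equivariant for diagram automorphisms.

**(L2)** Let σ be the generator with simple root α. Then ρ(σ)x_α = tr⁴x_α, and ρ(σ)² + (r²−1)ρ(σ) − r² has image in Rx_α.

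**(L3)** The lowest power of t occurring in ρ(x) is inf x.

To obtain (L3), apply the Charney length formula [CW, Theorem 5.1] to Δ^{−2N}x for large N. One uses that ρ(Δ) is a permutation matrix times t times a power of r.

For F₄ we follow Digne [Di]. Its Artin monoid is the fixed monoid of the diagram involution ι of E₆, with the same Δ [Mi]. Long roots are ι-fixed roots, and short roots correspond to orthogonal pairs {γ, ιγ}. Let ρ be the action on the ι-fixed submodule, which has rank 24.

Property (L3) persists. Indeed, at t = 0 and 0 < r < 1 the matrices of positive elements have nonnegative entries [CW, §4]. A nonzero such matrix does not kill the fixed vector Σx_α.

Fix an extension v of the t-adic valuation to an algebraic closure of ℚ(r,t).

**Lemma 4.1.** If v ≥ 0 on all eigenvalues of ρ(x), then x is conjugate into A⁺.

*Proof.* By Cayley–Hamilton and (L3), inf xʲ is bounded below for j ≥ 0. By (F1), the meet m = ⋀_{j≥0} xʲ exists. Then xm = ⋀_{j≥1} xʲ ≥ m, so m⁻¹xm ∈ A⁺. ∎

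### First-order terms

The following matrices are, up to normalisation, Marin's infinitesimal Krammer representation [Ma]. We derive what we need.

Fix a large irrational number μ. Embed R in ℝ[[h]] by r = e^h and t = e^{(μ−4)h}. In simply laced type, (L1) and (L2) give, for x ∈ P,

ρ(x) = 1 + 2h Σ_α lk_α(x) N_α + O(h²), where N_α = 1 − s_α + x_α⊗λ_α.

Here λ_α is a linear form with λ_α(x_α) = μ. So x_α spans the eigenspace of the simple eigenvalue μ of N_α.

If β ⊥ α, then N_β commutes with N_α. It therefore preserves ℝx_α, which gives λ_β(x_α) = 0. If α, β, γ form an A₂, the central element of that A₂ shows that N_β + N_γ commutes with N_α. This gives λ_β(x_α) = 1.

Thus λ_α = (x_α|·) for a W-invariant symmetric form. The value (x_α|x_β) is μ if α = β, is 0 if α ⊥ β, and is 1 otherwise. The form is positive definite because μ is large, and each N_α is self-adjoint.

For a root subsystem Z, put N_Z = Σ_{β∈Z} N_β, summing over roots up to sign. In type F₄, sum over the corresponding roots of E₆ and restrict to ι-fixed vectors.

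**Lemma 4.2.** Fix a root α, taken long in type F₄. Let 𝔅 be the algebra generated by N_α and the N_Z, where Z runs over the rank-two parabolic subsystems containing α. Then the commutant of 𝔅 has dimension at most 3. The eigenvalues μ, 2, 0 of N_α have distinct positive multiplicities.

*Proof.* Let U_Z be the span of the x_β with β ∈ Z. The eigenvalues of N_Z are μ + O(1) on U_Z and O(1) on its orthogonal complement. So 𝔅 contains the orthogonal projection onto U_Z. It also contains the projections onto the eigenspaces ℝx_α, E⁻ and E⁺ of N_α.

An operator commuting with the orthogonal projections onto two non-orthogonal lines acts on both by the same scalar. We use this to show that the commutant acts by scalars on E⁻ and on E⁺.

*Simply laced types.* For (α,β) = 1, put

u_β = x_β − x_{α−β}, w_β = x_β + x_{α−β} − (2/μ)x_α.

Taking one β for each A₂ containing α, the u_β form a basis of E⁻. The w_β, together with the x_δ for δ ⊥ α, form a basis of E⁺. Each basis vector spans some U_Z ∩ E^±. In particular 1 < dim E⁻ < dim E⁺.

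If β and β′ come from different A₂'s, then β′ is orthogonal to exactly one of β and α−β. Hence

(u_β|u_{β′}) = ±2, (w_β|w_{β′}) = 2 − 4/μ.

The roots β span the root space, by irreducibility. So each δ ⊥ α has (x_δ|w_β) = 2 for some β. This proves the claim.

*Type F₄.* The root α lies in four subsystems of type A₂, three of type B₂, and six parabolic ones of type A₁×A₁. They contribute the following vectors.

| Z | to E⁻ | to E⁺ |
|---|---|---|
| A₂ | u_β | w_β |
| B₂ | u_γ + u_{ιγ} | w = w_γ + w_{ιγ} and x_{α′} |
| A₁×A₁ | none | y_δ = x_δ + x_{ιδ} |

Here α′ is the other long root of the B₂. The multiplicities are 1, 7 and 16.

Since (u_β | u_γ + u_{ιγ}) = ±4, the commutant is scalar on E⁻. As before, it acts by one scalar on all the w_β and y_δ in the table. It acts by that scalar on their projections to each plane ⟨x_{α′}, w⟩.

Choose δ not orthogonal to α′. The pairings of w_β with (x_{α′}, w) are (2, 4−8/μ). Those of y_δ are (2, an integer). Since μ is irrational, the two projections span the plane. ∎

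### Images of half-twists

Let P₀ ≤ P have finite index. Let η: P₀ → P be a homomorphism with lk∘η = lk. We do not assume that η is injective.

**Proposition 4.3.** For each half-twist τ there is a unique half-twist τ′ such that η(τ^{2k}) = τ′^{2k} whenever k > 0 and τ^{2k} ∈ P₀. It has the same image in W as τ.

*Proof.* Let α be the root of τ. In type F₄ we may assume α is long, by the graph automorphism. Put x = η(τ^{2k}).

By (F3), every Z in Lemma 4.2 comes from a parabolic subgroup Q containing τ. So x commutes with the image under η of a power of z_Q. The first-order term of that image is a nonzero multiple of N_Z.

Consider the commutant over ℝ((h)) of these matrices and ρ(x). It has a basis over ℝ[[h]] that stays independent modulo h. The reductions commute with 𝔅, so its dimension is at most 3. It contains all powers of ρ(x), so ρ(x) has at most three eigenvalues.

Since ρ(x) = 1 + 2khN_α + O(h²), there are exactly three, with the multiplicities in Lemma 4.2. These multiplicities are distinct, so each eigenvalue is fixed by the Galois group and lies in ℚ(r,t). Each eigenvalue and its inverse are integral over R. So each is a unit ±rⁱtʲ of R.

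Comparing first-order terms gives i + j(μ−4) ∈ {2kμ, 4k, 0}. As μ is irrational, j ∈ {2k, 0}. By Lemma 4.1, x is conjugate to a positive word.

The gallery of this word crosses only one hyperplane, because lk(x) is supported on α. So the word is σ^{2k} for a generator σ. Uniqueness and independence of k follow from (F2). ∎

By (F2), the map τ ↦ τ′ preserves commutation.

**Lemma 4.4.** For each irreducible parabolic subgroup Q there is g ∈ P such that τ′ ∈ gQg⁻¹ for all half-twists τ ∈ Q.

*Proof.* By (F3) we may assume that Q has rank at least 2. Put Q₀ = Q ∩ P₀. Choose k > 0 with z_Qᵏ ∈ Q₀, and let x = η(z_Qᵏ).

Let E be a generalised eigenspace of ρ(x). Then κ(y) = v(det ρη(y)|_E) defines a homomorphism Q₀ → ℚ. By Proposition 4.3 it is nonnegative on positive powers of half-twists.

Its transfer κ̂: Q∩P → ℚ is therefore nonnegative on squares of half-twists. The element z_Q is homologous to a product of such squares, so κ̂(z_Q) ≥ 0. As z_Q is central, κ̂(z_Qᵏ) = [Q∩P : Q₀] κ(z_Qᵏ). So v ≥ 0 on all eigenvalues of ρ(x), and x is conjugate to a positive word.

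The reflections in the hyperplanes crossed by a positive word generate the same subgroup of W as its letters. Since lk(x) = k·lk(z_Q), the smallest parabolic subgroup Q′ containing x has the same image in W as Q. By (F3), Q′ = gQg⁻¹ with g ∈ P.

For τ ∈ Q, a power of τ′ commutes with x and so normalises Q′. Hence τ′ commutes with z_{Q′}. It does not centralise Q′, as its image in W shows. By (F2), τ′ ∈ Q′. ∎

## 5. Rigidity of virtual endomorphisms

**Theorem 5.1.** Let P₀ ≤ P have finite index and let η: P₀ → P be a homomorphism. Suppose that lk∘η = lk, and that f_*η is conjugate to the restriction of f_* for every pencil f. Then η is conjugation by an element of P.

*Proof.* **Step 1: rank two.** Let Q be irreducible of rank two, with linear pencil f. By Lemma 4.4 we can conjugate η so that τ′ ∈ Q for all half-twists τ ∈ Q.

The map f_*: Q∩P → π₁B_f is onto with kernel ⟨z_Q⟩. So there is u ∈ Q∩P with τ′² ∈ uτ²u⁻¹⟨z_Q⟩ for all these τ. Linking numbers show that the central factor is trivial. Thus, on Q, the map τ ↦ τ′ is conjugation by a pure element.

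**Step 2: extension to A.** By Step 1 and preservation of commutation, each g ∈ A gives an endomorphism φ_g of A with φ_g(σ_s) = (gσ_sg⁻¹)′.

Step 1 also gives φ_{gσ}(x) = φ_g(σxσ⁻¹) when σ is a generator or its inverse. It suffices to check this on generators x, where it is a statement in rank two. Put φ = φ₁. Induction on word length gives φ(τ) = τ′ for every half-twist τ.

Roots are unique in free groups, and squares of half-twists generate P. So f_*φ is conjugate to f_* on all of P, for every pencil f.

We show by induction that, for connected I ⊂ S, the restriction of φ to A_I is conjugation by a pure element. This is known for |I| ≤ 2, so let |I| ≥ 3.

**Step 3: choice of a pencil.** We choose two leaves a, b of I and put J = I∖{a,b}. On the flat V^J where the roots of J vanish, the roots of I restrict to linear forms in p = α_a and q = α_b. Let L be the complement in ℙ¹ of the zeros of the nonzero forms.

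We also choose a pencil f, built from roots of I, that restricts to a covering L → B_f with local degree one at the puncture q = 0.

- *Types A, D, E₆.* Take leaves with coefficient 1 in the highest root. The forms are p, q, p+q. Use the linear pencil spanned by α_a and the sum of the other simple roots on the path from a to b.
- *Types B₃, F₄.* Take the two ends. In standard coordinates V^J is x₂ = x₃, respectively x₃ = x₄ = 0. The forms are x₁, x₂, x₁±x₂. Use f = x₁/x₂.
- *Types E₇, E₈.* In Bourbaki's numbering take a = 1 and b = 7, respectively b = 8. Up to scalars the forms are p, q, p+q, 2p+q. Use the quadratic pencil of

  γ₁ = α₁, γ₂ = α₂+α₃+2α₄+2α₅+2α₆+α₇, γ₃ = α₁+α₂+2α₃+2α₄+α₅,

  adding α₈ to γ₂ in type E₈. It restricts to p²/(p+q)².

Let C be the centraliser of A_J in P_I. We claim there is a surjection

π₁L → C/⟨z_J, z_I⟩  (2)

with two properties. It sends loops around q = 0 and p = 0 to z_{I∖a} and z_{I∖b}. Its composite with f_* is induced by the covering L → B_f.

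To see this, multiply an element of C by a power of z_I to make it positive. By a theorem of Paris [Pa] (see also [Go, Théorème 0.5]), a positive element conjugating J into I is a product of elementary ribbons. These have the form Δ_{J′} or Δ_{J′}⁻¹Δ_{J′∪{s}}, where J′ is the current conjugate of J.

Now push V^J off itself by a small vector in the fundamental chamber of W_J. Ribbons of the first kind rotate this vector through a half-turn. Ribbons of the second kind cross a wall of the restricted arrangement positively.

So C is generated by z_J and the pushed-off loops in the complement of the restricted arrangement. The scalar loop gives z_Iz_J⁻¹. The two meridians give z_{I∖a}z_J⁻¹ and z_{I∖b}z_J⁻¹. Finally, f is regular with values in B_f along this complement. This proves the claim.

In particular, (2) is an isomorphism and f_* is injective on its target.

**Step 4: gluing.** By Lemma 4.4 assume φ(A_I) ⊂ A_I. By induction, φ is a conjugation on each of A_{I∖a} and A_{I∖b}. The retraction in (F3) lets us take the conjugators in P_I. So assume φ is the identity on A_{I∖a}.

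Write f_*φ = u f_*(·) u⁻¹. Then u commutes with f_*(z_{I∖a}). This is a simple loop around a puncture, so it generates its own centraliser. After conjugating φ by a power of z_{I∖a}, we have u = 1.

On A_{I∖b}, the map φ is conjugation by some c ∈ C. Then f_*(c) commutes with f_*(z_{I∖b}). Step 3 gives c ∈ ⟨z_{I∖b}, z_J, z_I⟩. So we may take c = z_Jᵏ.

Since σ_a and σ_b commute, z_Jᵏσ_a²z_J⁻ᵏ commutes with σ_b². We show that k = 0.

Let π_α be the orthogonal projection onto the line of α. The Dunkl connection d − (h/2πi) Σπ_α dlog α is flat. Its monodromy is x ↦ 1 + hΣ lk_α(x)π_α + O(h²).

The sum π_J of the π_α over the roots of J is a positive multiple of the projection onto their span. Since π_aπ_b = 0, the h³ term of our commutation relation is

0 = k[[π_J, π_a], π_b] = −k(π_aπ_Jπ_b + π_bπ_Jπ_a).

The projections of α_a and α_b to the span of J are negative multiples of fundamental weights of J. As J is connected, their inner product is positive. So k = 0, completing the induction.

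**Step 5.** Taking I = S and conjugating, we may assume τ′ = τ for all τ. For x ∈ P₀ we then have

η(x)τη(x)⁻¹ = (xτx⁻¹)′ = xτx⁻¹.

So x⁻¹η(x) is central. Its linking numbers vanish, so it is trivial. ∎

## 6. Proof of Theorem A

The two ranks are equal, by cohomological dimension. By symmetry assume W′ is not H₄.

Choose a finite-index normal subgroup G₀ of G with G₀ ≤ Γ and θ(G₀) ≤ Γ′. Let ϖ: Y → X and Y′ → X′ be the corresponding covers. We first show that θ is induced by an isomorphism Y → Y′, up to complex conjugation.

Squaring coordinates makes X(Bₙ) a finite cover of X(Aₙ). So for this purpose we may assume W′ is simply laced or F₄. Shrink G₀ so that Lemma 3.1 applies to both θ and θ⁻¹.

After a possible complex conjugation, Proposition 3.2 gives Ψ: Y → X′. The composite

Ψ_*θ⁻¹: θ(G₀) → Γ′

preserves the map to H₁(X′), and preserves all pencils up to conjugacy. The group P′ is the fibre product of Γ′ and ℤ^{𝒜′} over H₁(X′). So the composite lifts to a homomorphism as in Theorem 5.1, and is inner. Hence Ψ lifts to a morphism Ψ̃: Y → Y′ inducing θ.

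For each linear pencil f of X, Lemma 3.1 applied to θ⁻¹ gives F_f: Y′ → B_f. By Lemma 2.1(b), F_fΨ̃ = fϖ.

By Lemma 2.1(a), the map (fϖ)_f: Y → ∏B_f is finite and unramified. It factors through Ψ̃, so Ψ̃ is finite and unramified. The dimensions agree, so Ψ̃ is a covering. It is bijective on π₁, hence an isomorphism.

Lift it to a G₀-equivariant map Φ: X̃ → X̃′, undoing the complex conjugation if one was used. For γ ∈ G, the holomorphic automorphism Φ⁻¹θ(γ)⁻¹Φγ of X̃ commutes with G₀. By Lemma 2.1 it covers the identity of X. So it is an element of Γ centralising G₀, and is trivial by (F4). Thus Φ is G-equivariant. ∎

## 7. Proof of Theorem B

### The compactification

Let X̄ be the minimal wonderful model of X [DP]. Its boundary ∂ has simple normal crossings, with one component D_T for each proper irreducible parabolic subsystem T. A meridian of D_T has homology class e_T, the indicator function of T.

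Strata correspond to nested sets. Each open stratum is a product of projectivised complements of arrangements T/Z. Here T is irreducible, possibly the whole root system, and T/Z is its restriction to the flat of a parabolic subsystem Z ⊂ T.

The next lemma follows ideas of Hacking, Keel and Tevelev [HKT].

**Lemma 7.1.** Let Y → X be a finite cover and Ȳ the normalisation of X̄ in Y. Then Ȳ depends only on the variety Y.

*Proof.* The charts of [DP] have ratios of roots as coordinates. So the forms dlog(α/β) generate Ω¹(log ∂), and K+∂ has no base points.

Each arrangement T/Z is indecomposable. Indeed, taking Z ⊂ T standard, the simple roots outside Z restrict to a basis, and a root of full support involves all of them.

For an indecomposable essential arrangement, the subspace {(α(w)/α(z))_α : w arbitrary} determines the projective point z. This holds because a linear map preserving every hyperplane is scalar. So the logarithmic Gauss map of every open stratum is injective.

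By adjunction, K+∂ has positive degree on every curve. Hence it is ample.

The pair (Ȳ,∂) is toroidal, and its log canonical divisor is the pullback of K+∂. So Ȳ is Proj of the ring of logarithmic pluricanonical forms of Y. That ring depends only on Y. ∎

### An invariant

Let D be a boundary divisor and E ⊂ D an open one-dimensional stratum. Put

ν(D,E) = −(D·Ē)/|e(E)|,

where e(E) is the Euler characteristic. Let Σ(D) be the set of nonzero values of ν(D,·).

Suppose D̃ ⊂ Ȳ lies over D with ramification index d. Distinct components over D are disjoint, and open strata cover open strata without ramification. The projection formula gives Σ(D̃) = Σ(D)/d.

If A and A′ are commensurable, so are Ā and Ā′ [CuP]. Theorem A then gives isomorphic finite covers of X and X′, since both varieties are defined over ℝ. The isomorphism constructed in §6 is algebraic. By Lemma 7.1:

**(∗)** For each boundary divisor D of X̄, there is a boundary divisor D′ of X̄′ such that Σ(D) is a positive multiple of Σ(D′).

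We compute ν on X̄. A one-dimensional stratum E comes from a pair Z ⊂ T, with T irreducible and Z of corank two in T. Every such pair occurs. Then E is ℙ¹ minus m ≥ 3 points, one for each parabolic subsystem strictly between Z and T.

Each such subsystem has exactly one component T_j that is not a component of Z. The divisor D_{T_j} meets Ē transversally at the corresponding point. For each component Z_i of Z, let k_i be the number of T_j containing Z_i. Counting hyperplanes gives

Σ_j e_{T_j} = e_T + Σ_i (k_i−1) e_{Z_i}.

Principal divisors have degree zero on Ē, so Σ_U (D_U·Ē) e_U = 0 in H₁(X). The classes e_U of the divisors containing E are linearly independent. Therefore

ν(D_T, E) = 1/(m−2), ν(D_{Z_i}, E) = (k_i−1)/(m−2).  (3)

The first formula applies when T is proper. The value is 0 for every other divisor containing E.

When Z_i is a single hyperplane α, the number k_i counts the punctures defined by some root not orthogonal to α. For example, A₁ ⊂ A₃ has m = 3 and k = 2, so ν = 1.

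### Dₙ and Eₙ

In type Dₙ we always have m ≤ 4, since this holds in type Bₙ. By (3), every Σ(D′) lies in {1/2, 1, 3/2, 2}.

In type Eₙ all hyperplanes are conjugate. Let D be the divisor of one of them.

- The pair A₁ ⊂ A₃ gives ν = 1.
- The pair {x₁−x₂, x₁+x₂} ⊂ D₄ has punctures x₃, x₄, x₃±x₄. Here k = 2, so ν = 1/2.
- Take Z = ⟨α₁, α₂, α₅, α₆⟩ ⊂ E₆. The coefficients of (α₃, α₄) in roots outside Z have the five directions (1,0), (1,1), (1,2), (0,1), (2,3). Exactly the first three contain roots not orthogonal to α₁. So ν = 2/3.

Thus Σ(D) contains three numbers in the ratio 3 : 4 : 6. The set {1/2, 1, 3/2, 2} does not, so (∗) fails.

### F₄ and H₄

In type F₄ we always have m ≤ 6. For proper T we have m ≤ 4. For T = F₄ there are three cases, up to conjugacy and the graph automorphism:

| Flat | Restricted forms |
|---|---|
| (y, z, 0, 0) | y, z, y±z |
| (y, y, z, 0) | y, z, y±z, 2y±z |
| (y, y, y, z) | y, z, y±z, 3y±z |

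By (3), every nonzero ν is a quotient of positive integers at most 5.

In type H₄, let g be the golden ratio. The roots are the vectors ±2e_i, the vectors (±1,±1,±1,±1), and the even permutations of (±g, ±1, ±g⁻¹, 0).

Take Z = {e₁, e₂}. The ratio of the last two coordinates of a root outside Z takes the twelve values

0, ∞, ±1, ±g, ±g⁻², ±g⁻¹, ±g².

Exactly the first eight occur for roots with nonzero first coordinate. So ν = 7/10.

All hyperplanes of H₄ are conjugate, and H₄ has a parabolic subsystem of type A₃. So a hyperplane divisor has both 1 and 7/10 in Σ(D). Their ratio involves the prime 7, so (∗) fails.

This settles the four pairs. The rest of Theorem B follows from the results of [CuP] and [So] quoted in §1. ∎

## 8. Proof of Theorem C

Let φ ∈ Aut(A). The subgroup P is characteristic [CoP], so φ acts on Γ. By Theorem A, this action is induced by a holomorphic or antiholomorphic automorphism Ψ of X. Complex conjugation induces χ, so we may assume Ψ is holomorphic.

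By Lemma 7.1, Ψ permutes the boundary divisors of X̄. Suppose it sends the divisor of a hyperplane to D_T. We show that T is a single hyperplane, using the automorphism of A^{ab} induced by φ.

In type Eₙ, A^{ab} = ℤ. So the number of hyperplanes of T is ±1 modulo |𝒜|. That number is at most |𝒜|−2, so it equals 1.

In type F₄, A^{ab} = ℤ². So the pair counting the long and short hyperplanes of T is congruent to a primitive vector modulo ℤ(12,12). If T has rank at least 2, the pair is one of (3,0), (0,3), (2,2), (6,3), (3,6). Each is divisible by 2 or 3, so none is possible.

Hence Ψ permutes the hyperplane divisors. It therefore pulls back ratios of roots to constant multiples of ratios of roots. So Ψ is a projective linear map preserving 𝒜.

The map Ψ and its complex conjugate permute 𝒜 in the same way. Since 𝒜 is indecomposable they are equal, so Ψ is real.

Compose with an element of W so that Ψ preserves the fundamental chamber. Then compose with a graph automorphism so that it preserves each wall. Now Ψ is diagonal in the basis of simple roots, with positive entries. It permutes the finitely many hyperplanes of each edge pencil, so adjacent entries are equal. Thus Ψ is the identity.

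So, modulo inner automorphisms, graph automorphisms and χ, the map φ is trivial on Γ. By (F4) it is trivial on Ā. Therefore φ(σ_s) = σ_sδ^{k_s}, where δ generates Z(A) and conjugate generators have the same k_s. We must also have φ(δ) = δ^{±1}.

In type Eₙ this says 1 + k·length(δ) = ±1, so k = 0. The graph automorphism of E₆ is conjugation by Δ. The automorphism χ is not inner, since it acts by −1 on A^{ab}. This proves (1).

In type F₄ we have δ = Δ, and the condition is 1 + 12(k₁+k₃) = ±1. So k₃ = −k₁, and φ is a power of the automorphism displayed in (2). The graph automorphism inverts that automorphism, and χ commutes with both. The resulting group D_∞ × ℤ/2 acts faithfully on A^{ab}, so it embeds in Out(A). This proves (2). ∎
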